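# The total absolute curvature of submanifolds in Cartan–Hadamard manifolds of dimension at most six

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we extend the Chern–Lashof inequality to nonpositively curved ambient spaces. We prove that every closed submanifold of a Cartan–Hadamard manifold of dimension at most six has total absolute curvature at least $2$. In particular, the total Gauss–Kronecker curvature of a convex hypersurface in such a manifold is at least the volume of the unit sphere. This answers the question of Willmore–Saleemi and Gromov in these dimensions. We obtain the same inequality in every dimension for a class of Cartan–Hadamard manifolds which includes the conformally flat ones and the sufficiently pinched ones.

## 1. Introduction

Let $n,r$ be positive integers and put $d=n+r$. Let $N^d$ be a *Cartan–Hadamard manifold*, that is, a complete simply connected Riemannian manifold with sectional curvature $K\le0$. Let $f:M^n\to N^d$ be a smooth immersion of a closed manifold, with unit normal bundle $B$. For $\xi\in B$, we write $A_\xi$ for the shape operator and $G(\xi)=\det A_\xi$ for the Lipschitz–Killing curvature. With $B_+=\{\xi\in B\mid A_\xi>0\}$, we set
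$$
\tau(f)=\frac1{\operatorname{vol}(S^{d-1})}\int_B|G|\,d\mu_B,\qquad
\tau_+(f)=\frac1{\operatorname{vol}(S^{d-1})}\int_{B_+}G\,d\mu_B .
$$
The number $\tau(f)$ is the *total absolute curvature*. Since $B_+$ and $-B_+$ are disjoint, $\tau(f)\ge2\tau_+(f)$.

**Fact 1.1** ([CL]). *If $N$ is Euclidean space, then $\tau(f)\ge2$. Equality holds exactly for convex hypersurfaces of $(n+1)$-dimensional affine subspaces.*

Yamauchi [Y] extended this inequality to frontals, a class of submanifolds with singularities, and lists its versions in other ambient spaces. Whether it holds in every Cartan–Hadamard manifold is a question going back to Willmore and Saleemi [WS] and to Gromov [BGS, p. 66]. For a smooth convex hypersurface $\Gamma$ with Gauss–Kronecker curvature $GK$, it asks whether
$$
\int_\Gamma GK\ \ge\ \operatorname{vol}(S^{d-1}).\tag{1.1}
$$
For $d\le3$, this follows from the Gauss–Bonnet theorem. For $d\ge4$, it is recorded as an open problem in [GHRS, G2]. It has been proved under additional assumptions:

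- when $K$ is constant near $\Gamma$ [GSt];
- when $N$ has nullity at least $d-3$ [G1];
- when $K$ is negatively pinched and $\Gamma$ is small [G2];
- when $d=4,5$ and the pinching is sufficiently tight [G2].

By work of Kleiner [K] and Ghomi–Spruck [GS], (1.1) implies the Euclidean isoperimetric inequality in $N$. The latter was recently established by other methods [CGW, O], which do not give (1.1).

Our main result needs no additional assumption on the curvature or on the submanifold.

**Theorem A.** *Let $N^d$ be a Cartan–Hadamard manifold with $d\le6$. Then every immersion $f:M^n\to N^d$ of a closed manifold satisfies*
$$
\tau_+(f)\ge1,\qquad\text{and hence}\qquad\tau(f)\ge2 .
$$
*In particular, (1.1) holds for every smooth convex hypersurface of $N$.*

Small geodesic spheres show that the constants are sharp in every $N$.

Our proof does not cover general manifolds with $d\ge7$, but the method gives the following in all dimensions. We choose the sign of the curvature tensor so that $R(u,v,u,v)=-K(u,v)|u\wedge v|^2\ge0$. We call $R$ *decomposable* if, at each point, it is a finite sum of tensors $(\alpha\wedge\beta)\otimes(\alpha\wedge\beta)$ with covectors $\alpha,\beta$.

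**Theorem B.** *The conclusion of Theorem A holds for every $d$ if $R$ is decomposable. This is the case if $N$ is conformally flat. It is also the case if $-\kappa\le K\le-\delta_d\,\kappa$ for some function $\kappa\ge0$ on $N$, where $\delta_d<1$ depends only on $d$.*

As in [G1, G2], we start from the Chern–Gauss–Bonnet formula. There the term linear in $R$ has a favorable sign, but the quadratic term does not. We apply the formula to the gradient of an auxiliary convex function. This function solves an obstacle problem, chosen so that the total contribution from outside $f(M^n)$ is nonpositive. At its corners the integrand need not have a sign, and we integrate along segments in the subdifferential. The dimension enters in this step and in an inequality for five-dimensional curvature tensors.

Section 2 introduces curvature measures of convex functions. Theorems A and B are proved in Section 3. Section 4 treats the equality case for strictly convex hypersurfaces, the total mean curvature, and frontals. An elementary lemma is proved in the appendix.

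## 2. Convex functions and their curvature measures

Put $X=f(M^n)$ and fix $o\in X$. We write $|x|=\operatorname{dist}(o,x)$ and $\log_x=\exp_x^{-1}$, and we denote the metric by $g$.

We first reduce to $K<0$. For $u=\varepsilon|x|^2$, the complete metric $e^{2u}g$ has curvature tensor
$$
e^{2u}\Big(R+\sum_{i<j}(s_i+s_j)\,(e^i\wedge e^j)\otimes(e^i\wedge e^j)\Big).
$$
Here $s_i$ are the eigenvalues of $\operatorname{Hess}u-du\otimes du+\frac12|du|^2g$, and $e^i$ is a corresponding orthonormal coframe. Since $s_i+s_j>0$, the new metric is negatively curved, and its curvature tensor is decomposable if $R$ is. Moreover, $\tau$ and $\tau_+$ are continuous in $\varepsilon$. **In Sections 2 and 3, we therefore assume $K<0$.**

### 2.1. Curvature polynomials

We regard $R$ and symmetric bilinear forms $H$ as elements of the commutative algebra $\bigoplus_j\Lambda^j\otimes\Lambda^j$ of double forms. For $0\le2k\le d$, let $T_k(H)$ be the coefficient of $d\mathrm{vol}\otimes d\mathrm{vol}$ in
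$$
\frac{R^k}{k!}\,\frac{H^{d-2k}}{(d-2k)!}.
$$
Let $e_1,\dots,e_d$ be any basis of unit volume in which $H$ is diagonal, with entries $h_i$. Then
$$
T_k(H)=\sum_{|I|=2k}P(e_I)\prod_{i\notin I}h_i,\qquad P(e_I):=\frac{R^k}{k!}(e_I;e_I).\tag{2.1}
$$
Thus $T_0(H)=\det H$ and $P(e_i,e_j)=R(e_i,e_j,e_i,e_j)\ge0$. For $|I|=4$, $P(e_I)$ is the Gauss–Bonnet integrand of the restriction of $R$ to the span of $e_I$, up to a positive factor.**Fact 2.1** (Milnor, see [C]). *A four-dimensional algebraic curvature tensor whose sectional curvatures do not change sign has nonnegative Gauss–Bonnet integrand.*

Hence $P(e_I)\ge0$ for $|I|=4$. By simultaneous diagonalization, $T_0,T_1,T_2$ are nonnegative and nondecreasing on $\{H\ge0\}$.

**Lemma 2.2.** *There is a constant $\theta<\frac12$ with the following property. Let $R$ be an algebraic curvature tensor on $\mathbf R^5$ with $R(u,v,u,v)\ge0$. Put $s_k=\sum_{|I|=2k}P(e_I)$ for an orthonormal basis. Then $s_2\le\theta s_1^2$.*

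*Proof.* Put $J_v=R(\cdot,v,\cdot,v)$, $\operatorname{Ric}(v,v)=\operatorname{tr}J_v$ and $S=\operatorname{tr}\operatorname{Ric}$. Then
$$
s_1=\tfrac12S,\qquad s_2=\tfrac18\big(S^2-4|\operatorname{Ric}|^2+|R|^2\big),
$$
where $|R|^2=\sum R_{ijkl}^2$. For a standard Gaussian vector $v$, Wick's formula and the Bianchi identity give the classical identities
$$
\mathbb E\,|J_v|^2=|\operatorname{Ric}|^2+\tfrac32|R|^2,\qquad
\mathbb E\,(\operatorname{tr}J_v)^2=S^2+2|\operatorname{Ric}|^2 .
$$
Since $J_v\ge0$, we have $|J_v|\le\operatorname{tr}J_v$, and so $|R|^2\le\frac23(S^2+|\operatorname{Ric}|^2)$. Using $|\operatorname{Ric}|^2\ge S^2/5$, we obtain
$$
s_2\le\tfrac5{24}\big(S^2-2|\operatorname{Ric}|^2\big)\le\tfrac18S^2=\tfrac12s_1^2 .
$$

Suppose that equality holds and $R\ne0$. Then $\operatorname{Ric}$ is a positive multiple of the identity, and $J_v$ has rank one for every unit vector $v$. Since $J_vv=0$, the images of the $J_v$ form a continuous tangent line field on $S^4$, which is impossible. The lemma follows because the tensors under consideration with $s_1=1$ form a compact set. ∎

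### 2.2. Measures on the subdifferential

For a convex function $F:N\to\mathbf R$, we put
$$
\partial F(x)=\{p\in T_xN\mid F(z)\ge F(x)+\langle p,\log_xz\rangle\ \text{ for all }z\in N\}
$$
and $\Lambda_F=\{(x,p)\mid p\in\partial F(x)\}\subset TN$. A pair $(p,H)$ is a *subjet* of $F$ at $x$ if
$$
F(\exp_xv)\ge F(x)+\langle p,v\rangle+\tfrac12H(v,v)+o(|v|^2).
$$

A *gauge* is a continuous function $Y$ on the bundle of forms $H\ge0$ with the following properties on each fiber. It is concave, nondecreasing and homogeneous of degree one. It is positive on definite forms and zero on singular forms. Given a gauge, we define on $\Lambda_F$
$$
y(x,p):=\sup\{Y(H)\mid H\ge0,\ (p,H)\text{ is a subjet of }F\text{ at }x\}\in[0,\infty].
$$
The sets $\{y>c\}$ are countable unions of closed sets, so $y$ is Borel. The subjets at a point form a convex set. Therefore
$$
y(x,\cdot)\text{ is concave on }\partial F(x).\tag{2.2}
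$$

**Fact 2.3** ([GW]). *If $F$ is convex and $\varphi$ is smooth with positive definite Hessian, then $F+\varphi$ is a uniform limit of smooth convex functions.*

In particular, every convex function is a locally uniform limit of smooth convex functions. If the limit is $C^1$, convexity implies that the gradients converge locally uniformly.

Since $T_k$ is a linear combination of minors, there is a smooth $d$-form $\Theta_k$ on $TN$ with
$$
(\nabla u)^*\Theta_k=T_k(\operatorname{Hess}u)\,d\mathrm{vol}
$$
for all smooth $u$. We take $\Theta_0$ to be the volume form of the fibers, extended by the Levi-Civita connection. The next lemma is an instance of Fu's theory of Monge–Ampère functions [F]. We include a proof.

**Lemma 2.4.** *The set $\Lambda_F$ is a Lipschitz $d$-manifold. Integration of $\Theta_k$ and of the pullback of $d\mathrm{vol}$ defines Radon measures $\mu_k=\mu_k[F]$ and $\omega=\omega[F]$ on it, with the following properties.*

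1. *They are weakly continuous under locally uniform convergence of $F$. Their total variations over a compact subset of $N$ are bounded uniformly for $1$-Lipschitz $F$.*
2. *At almost every $(x,p)\in\Lambda_F$, there are subjets $(p,H_j)$ with $H_j\ge0$ and numbers $a_j>0$ such that $Y(H_j)\to y(x,p)$, while $a_jT_k(H_j)$ and $a_j$ converge to the densities of $\mu_k$ and $\omega$, respectively.*

*In particular, $\mu_0,\mu_1,\mu_2,\omega$ are nonnegative.*

*Proof.* We use normal coordinates at $o$, regard $p$ as a covector, and work over the interior of a large closed ball. For large $\lambda$, the function $\tilde F=F+\frac\lambda2|x|^2$ is $1$-strongly convex in these coordinates on the ball. We extend it by $+\infty$ and denote its Legendre transform by $F^*$. Then $\nabla F^*$ is $1$-Lipschitz, and
$$
w\longmapsto(x,p)=\big(\nabla F^*(w),\,w-\lambda\nabla F^*(w)\big)
$$
is a bi-Lipschitz parametrization of $\Lambda_F$ over the open ball.

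For a locally uniformly convergent sequence of convex functions, we can use a single $\lambda$. The parametrizations are then uniformly Lipschitz and converge locally uniformly. Thus (1) follows from the weak continuity of Jacobian minors. By Fact 2.3, the measures do not depend on the choices made.

Let $w$ be a point where $\nabla F^*$ has a derivative $W\ge0$. Put $E_{ij}=\lambda\delta_{ij}+\Gamma_{ij}^kp_k$, which is positive definite for large $\lambda$. For $H\ge0$, the pair $(p,H)$ is a subjet exactly when
$$
\tilde F(x+v)\ge\tilde F(x)+w\cdot v+\tfrac12(H+E)(v,v)+o(|v|^2).
$$
By Legendre duality, this is equivalent to $W\le(H+E)^{-1}$. Taking $H=0$ gives $W\le E^{-1}$. Set
$$
W_\varepsilon=(1-\varepsilon)W+\varepsilon E^{-1},\qquad H_\varepsilon=W_\varepsilon^{-1}-E\ge0 .
$$
Then $(p,H_\varepsilon)$ is a subjet. For any other subjet $(p,H)$ with $H\ge0$, we have
$$
H_\varepsilon\ge\big((1-\varepsilon)(H+E)^{-1}+\varepsilon E^{-1}\big)^{-1}-E\longrightarrow H\qquad(\varepsilon\to0).
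$$
Hence $Y(H_\varepsilon)\to y(x,p)$.

The differential of $x$ is $W\,dw$, and the covariant differential of $p$ is $(I-EW)\,dw$. Up to a common positive factor, the densities of $\omega$ and $\mu_k$ are therefore polynomials in $W$ which equal $\det W$ and $\det W\cdot T_k(W^{-1}-E)$ for invertible $W$. This proves (2). ∎

We now fix notation for the rest of the paper. The function
$$
\varphi_0(x)=\sqrt{1+|x|^2}-\max_{z\in X}\sqrt{1+|z|^2}
$$
is smooth and $1$-Lipschitz, has positive definite Hessian, and is nonpositive on $X$. Choose $\varrho>0$ with $\varphi_0(x)\ge|x|/2$ for $|x|\ge\varrho$, and put $\Omega=\{|x|\le\varrho+1\}$.

**Lemma 2.5.** *Let $a>0$, and let $F$ be convex with $F(o)\le0$ and $F\ge2a\varphi_0$. Then $|x|<\varrho$ for all $(x,p)\in\Lambda_F$ with $|p|<a$. If $\eta_k$ $(0\le2k\le d)$ are smooth functions with compact support in $[0,a^2/2)$ and $\eta_{k+1}'=-\eta_k$, then*
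$$
\sum_k(-1)^k\int\eta_k\big(\tfrac12|p|^2\big)\,d\mu_k=\int_{\mathbf R^d}\eta_0\big(\tfrac12|v|^2\big)\,dv.\tag{2.3}
$$

*Proof.* For $|x|\ge\varrho$, the radial component of a subgradient is at least $(F(x)-F(o))/|x|\ge a$.

The form $\sum_k(-1)^k\eta_k(|p|^2/2)\,\Theta_k$ is closed. This is the Mathai–Quillen form of the Chern–Gauss–Bonnet theorem, with a general radial profile ([MQ], [BGV, §1.6]).

Let $u$ be a smooth convex function close to $F$, and let $\lambda$ be large. Along $\{|x|=\varrho\}$, the linear homotopy from $\nabla u$ to $\lambda\nabla|x|^2$ avoids the support of this form. By Stokes' theorem, the two vector fields give the same integral over $\{|x|\le\varrho\}$. As $\lambda\to\infty$, the second integral tends to the right-hand side of (2.3). We conclude by Lemma 2.4 (1). ∎

**Lemma 2.6.** *Let $F$ be convex with $F\le\psi:=L\operatorname{dist}(\cdot,X)$, and put $Z_0=\{(x,p)\in\Lambda_F\mid F(x)=\psi(x),\ |p|<L\}$. Then, for every Borel function $\eta\ge0$,*
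$$
\int_{Z_0}\eta\big(\tfrac12|p|^2\big)\,d\mu_0\le\tau_+(f)\int_{\mathbf R^d}\eta\big(\tfrac12|v|^2\big)\,dv .
$$

*Proof.* For $(x,p)\in Z_0$ and $z\in X$, we have $\langle p,\log_xz\rangle\le-L\operatorname{dist}(x,X)$. Taking a nearest point $z$ shows that $x=f(m)$ for some $m$. The function $\langle p,\log_xf(\cdot)\rangle$ has a maximum at $m$. Hence $p$ is a normal vector at $m$ and $A_p\le0$.

Thus $Z_0$ lies in the immersed normal bundle of $f$. At almost every point of $Z_0$, the tangent planes of $\Lambda_F$ and of this bundle agree. On the normal bundle, $|\Theta_0|=|\det A_p|\,d\mathrm{vol}_M\,dp$. The assertion follows by integrating over $\{A_p\le0\}$ in polar coordinates. ∎

### 2.3. Envelopes

Let $Y$ be a gauge, and let $\ell$ be a continuous function on $TN$ which is affine on each fiber. With $\psi=L\operatorname{dist}(\cdot,X)$, let $\mathcal S(\ell)$ be the set of smooth convex functions $u\le\psi$ on $N$ such that
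$$
Y(\operatorname{Hess}u)\ge\ell(x,\nabla u)\quad\text{on }\Omega.\tag{2.4}
$$
Every convex function below $\psi$ is $L$-Lipschitz. The following is a version of Perron's method (cf. [CIL]).

**Lemma 2.7.** *Suppose that $\mathcal S(\ell)\ne\emptyset$, and put $U=\sup\mathcal S(\ell)$. Then $U$ is a locally uniform limit of elements of $\mathcal S(\ell)$. If $U(x)<\psi(x)$ and $(p,H)$ is a subjet of $U$ at $x$ with $H>0$, then $x\in\Omega$ and $Y(H)\le\ell(x,p)$.*

*Proof.* Put $m_\varepsilon(u,v)=\frac12(u+v+b(u-v))$, where $b$ is smooth, even and convex, with $b(s)=|s|$ for $|s|\ge\varepsilon$. The gradient of $m_\varepsilon(u,v)$ is a convex combination of $\nabla u$ and $\nabla v$. Its Hessian dominates the same combination of the Hessians. Hence $m_\varepsilon(u,v)-\varepsilon\in\mathcal S(\ell)$ for $u,v\in\mathcal S(\ell)$. Together with equicontinuity, this gives the first assertion.

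Suppose that the second assertion fails. Choose a smooth $v$ with $v(x)=U(x)$, $\nabla v(x)=p$ and $\operatorname{Hess}v(x)=H-\varepsilon'g$, where $\varepsilon'>0$ is small. On a small closed ball $V$ about $x$, the function $v$ is convex and satisfies (2.4) on $V\cap\Omega$. For some $c>0$, we also have $v+c<\psi$ on $V$ and $v+3c<U$ on $\partial V$.

Take $u\in\mathcal S(\ell)$ with $u>U-c$ on $V$. For $\varepsilon<c$, the function $m_\varepsilon(u,v+c)-\varepsilon$, extended by $u-\varepsilon$ outside $V$, belongs to $\mathcal S(\ell)$. It exceeds $U$ at $x$, a contradiction. ∎

## 3. Proof of Theorems A and B

### 3.1. Proof of Theorem A

In polar coordinates on the normal bundle, one finds
$$
\tau_+(f)=(2\pi)^{-d/2}\int_{\{A_p>0\}}\det A_p\;e^{-|p|^2/2}\,d\mathrm{vol}_M\,dp .
$$
So $\tau_+$ does not change when $N$ is replaced by $N\times\mathbf R^{6-d}$. Making this replacement before the conformal change of Section 2, we may assume that $d=6$ and $K<0$.

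Now $T_2$ is quadratic in $H$, and $T_3$ does not depend on $H$. We write
$$
D=D(p):=1-|p|^2 .
$$
For a constant $C>0$ and $H\ge0$, let $Y(H)$ be the unique number $Y\ge0$ such that
$$
T_0(H)=\tfrac18Y^4\,T_2(H)+CY^6.\tag{3.1}
$$

**Lemma 3.1.** *The function $Y$ is a gauge. If $C$ is sufficiently large, then for all $H\ge0$ over $\Omega$,*
$$
T_1(H)\ge\tfrac12Y(H)^2\,T_2(H)+\tfrac18Y(H)^4\,|T_3|.\tag{3.2}
$$

*Proof.* Continuity, homogeneity and the description of the zero set follow directly from (3.1). The set $\{Y\ge1\}$ consists of the forms $H>0$ with $(T_2/8+C)/T_0\le1$. By (2.1), Fact 2.1 and simultaneous diagonalization, this quotient is convex and nonincreasing in $H$. Therefore $Y$ is concave and nondecreasing.

To prove (3.2), we may assume that $H>0$ and $Y(H)=1$. Let $\gamma_1\ge\dots\ge\gamma_6$ be the reciprocals of the eigenvalues of $H$, with orthonormal eigenvectors $e_i$. Put
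$$
s_k=\frac{T_k}{T_0}=\sum_{|I|=2k}P(e_I)\prod_{i\in I}\gamma_i .
$$
By (3.1), $s_2\le8$ and $\gamma_1\cdots\gamma_6\le1/C$.

Let $s_2'$ be the part of $s_2$ with $6\notin I$. Apply Lemma 2.2 to the span of $e_1,\dots,e_5$ with the inner product $H$. This gives $s_2'\le\theta s_1^2$. Since also $s_2'\le8$, we get $s_2'\le\sqrt{8\theta}\,s_1$.

Since $K<0$ on the compact set $\Omega$, the product $\gamma_1\gamma_2$ is bounded by a constant multiple of $s_1$. So, with a constant $c$ independent of $C$ and $H$,
$$
s_2-s_2'\le c\,s_1\gamma_3\gamma_6\le c\,s_1C^{-1/3},\qquad
|s_3|\le c\,s_1\gamma_3\gamma_4\gamma_5\gamma_6\le c\,s_1C^{-2/3}.
$$
Consequently,
$$
\tfrac12s_2+\tfrac18|s_3|\le\big(\sqrt{2\theta}+cC^{-1/3}+cC^{-2/3}\big)s_1 .
$$
Since $2\theta<1$, the right-hand side is at most $s_1$ for large $C$. ∎

We fix such a $C$. We would like to solve the obstacle problem for $Y(\operatorname{Hess}F)=\sqrt{D(\nabla F)}$. Since $\sqrt D$ is concave, Lemma 2.7 does not apply. We will replace $\sqrt D$ by one of its tangent planes, selected by a fixed point argument.

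For a convex function $F$, let $p_0(x)$ be the element of least norm in $\partial F(x)$. It satisfies $\langle p_0,p-p_0\rangle\ge0$ for all $p\in\partial F(x)$. If $F$ is bounded below and $\delta>0$, we set
$$
F_\delta(x)=\min_{z\in N}\Big(F(z)+\sqrt{\delta^2+\operatorname{dist}(x,z)^2}\Big).
$$

**Lemma 3.2.** *The minimum is attained at a unique point $x'$. The function $F_\delta$ is convex and $C^1$, and $\inf F\le F_\delta\le F+\delta$. Its gradient $q=\nabla F_\delta(x)$ has the following properties.*

1. *$|q|<1$ and $\operatorname{dist}(x,x')=\delta|q|/\sqrt{1-|q|^2}$.*
2. *The parallel transport of $q$ to $x'$ along the geodesic belongs to $\partial F(x')$.*
3. *$\langle p,q\rangle\ge|q|^2$ for every $p\in\partial F(x)$.*

*Proof.* The kernel $\sqrt{\delta^2+\operatorname{dist}^2}$ is smooth and convex on $N\times N$, and it is strictly convex and proper in $z$. Hence $x'$ is unique and continuous in $x$, and $F_\delta$ is convex. A smooth function touches $F_\delta$ from above at $x$, so $F_\delta$ is differentiable there, with
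$$
q=-\frac{\log_xx'}{\sqrt{\delta^2+\operatorname{dist}(x,x')^2}}.
$$
This gives (1). Property (2) is the first-order condition at $x'$. Adding the inequalities
$$
F(x)\ge F(x')+|q|\operatorname{dist}(x,x'),\qquad F(x')\ge F(x)+\langle p,\log_xx'\rangle
$$
gives (3). ∎

Choose $a\ge2$ such that $\varphi:=2a\varphi_0$ satisfies $Y(\operatorname{Hess}\varphi)\ge3$ on $\Omega$. Put
$$
\lambda=2+(4a+1)^2,\qquad L=\lambda+4a,\qquad\psi=L\operatorname{dist}(\cdot,X).
$$

**Proposition 3.3.** *There is a convex function $F$ with $\varphi\le F\le\psi$ which has the following properties.*

1. *On $\Lambda_F\cap\{|p|<1\}$, we have $y^2\ge D$ almost everywhere with respect to $\mu_2+\omega$.*
2. *For every $(x,p)\in\Lambda_F$ with $F(x)<\psi(x)$ and $|p|<1$, there is $q\in\partial F(x)$ such that*
$$
|q|^2\le\langle p,q\rangle,\qquad y(x,p)^2\le1-\langle p,q\rangle .
$$

*Proof.* Let $\mathcal K$ be the set of convex functions between $\varphi$ and $\psi$. It is convex, and it is compact under locally uniform convergence. Fix $\delta>0$. For $F\in\mathcal K$, put $q=\nabla F_\delta$ and
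$$
\ell_F(x,p)=\frac{1-\langle p,q(x)\rangle}{\sqrt{1-|q(x)|^2}} .
$$
This is the tangent plane of $\sqrt D$ at $q(x)$. Hence
$$
\ell_F(x,p)\ge\sqrt{D(p)}\qquad(|p|\le1).\tag{3.3}
$$
By uniqueness of $x'$, the restriction $q|_\Omega$ depends continuously on $F$ in the uniform norm.

*Step 1: a strict subsolution.* By Fact 2.3, there is a smooth convex $u$ such that
$$
0\le\lambda(F_\delta-\delta)+\varphi-u\le1\ \text{ on }N,\qquad|\nabla u-\lambda q-\nabla\varphi|\le1\ \text{ on }\Omega .
$$
Put $w=u+\varphi$. The function $\lambda(F_\delta-\delta)+2\varphi$ is $L$-Lipschitz and nonpositive on $X$, so $w\le\psi$. On $\Omega$, we have
$$
1-\langle\nabla w,q\rangle\le1-\lambda|q|^2+(4a+1)|q|\le2(1-|q|^2).
$$
Thus $\ell_F(x,\nabla w)\le2$, whereas $Y(\operatorname{Hess}w)\ge3$. So $U_F:=\sup\mathcal S(\ell_F)$ is defined, and $U_F\ge w\ge2\varphi-\mathrm{const}$.

*Step 2: a fixed point.* Let $0<\varepsilon<1$, and suppose that $|\ell_F-\ell_{F'}|\le\varepsilon$ for $x\in\Omega$ and $|p|\le L$. If $v$ belongs to either $\mathcal S(\ell_F)$ or $\mathcal S(\ell_{F'})$, then $(1-\varepsilon)v+\varepsilon w$ belongs to both. Hence $|U_F-U_{F'}|\le\varepsilon(\psi-w)$.

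Therefore $F\mapsto\max(U_F,\varphi)$ is a continuous map of $\mathcal K$ into itself. By the Schauder–Tychonoff theorem, it has a fixed point $F$.

We claim that $F=U_F$. Otherwise $U_F-\varphi$, which tends to $+\infty$ at infinity, has a negative minimum at some $x$. Lemma 2.7 gives $x\in\Omega$ and
$$
3\le Y(\operatorname{Hess}\varphi(x))\le\ell_F(x,\nabla\varphi(x)).
$$
But $F=\varphi$ near $x$, so Lemma 3.2 (3) gives $\ell_F(x,\nabla\varphi(x))\le1$. This contradiction proves the claim.

*Step 3: the limit.* Take $\delta_j\to0$ such that the corresponding fixed points $F^j$ converge to some $F\in\mathcal K$. By Lemma 2.7, (3.1) and (3.3), $F$ is a locally uniform limit of smooth convex functions satisfying $T_0\ge\frac18D_+^2T_2+CD_+^3$ on $\Omega$, where $D_+=\max(D,0)$. Lemmas 2.4 (1) and 2.5 yield
$$
\mu_0\ge\tfrac18D^2\mu_2+CD^3\omega\quad\text{on }\{|p|<1\}.
$$
On the other hand, Lemma 2.4 (2) and (3.1) give
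$$
\mu_0=\tfrac18y^4\mu_2+Cy^6\omega\ \text{ on }\{y<\infty\},\qquad\mu_2=\omega=0\ \text{ on }\{y=\infty\}.\tag{3.4}
$$
Comparing these proves (1).

Let $(x,p)$ be as in (2). If $y(x,p)=0$, take $q=p$. Otherwise, let $(p,H)$ be a subjet with $H>0$, and let $\varepsilon>0$ be small. By uniform convergence, $F^j$ has subjets $(p_j,H_j)\to(p,H-\varepsilon g)$ at points $x_j\to x$. Put $q_j=\nabla(F^j)_{\delta_j}(x_j)$. For large $j$, Lemmas 3.2 (3) and 2.7 give
$$
|q_j|^2\le\langle p_j,q_j\rangle,\qquad
Y(H_j)^2\le\frac{(1-\langle p_j,q_j\rangle)^2}{1-|q_j|^2}\le1-\langle p_j,q_j\rangle .
$$
In particular, $|q_j|\le|p_j|$ stays away from $1$. By Lemma 3.2 (1) and (2), every limit point of $q_j$ belongs to $\partial F(x)$. Letting $\varepsilon\to0$, taking the supremum over $H$, and using the compactness of $\partial F(x)$, we obtain (2). ∎

We fix this $F$. For $0<t\le1$, define $c_t:\Lambda_F\to\Lambda_F$ by
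$$
c_t(x,p)=\big(x,\ p_0(x)+t(p-p_0(x))\big).
$$
The next lemma is a measure contraction property along faces. Estimates of this type for Lebesgue measure appear in [CD].

**Lemma 3.4.** *The map $c_t$ is Borel, and $\mu_2\ge t^2(c_t)_*\mu_2$.*

*Proof.* Let $h\ge0$ be continuous with compact support in $TN$. Since $T_2$ is quadratic and nondecreasing, smooth convex functions $u,v$ satisfy
$$
\int h\,d\mu_2[tu+(1-t)v]\ \ge\ t^2\int h\big(x,tp+(1-t)\nabla v(x)\big)\,d\mu_2[u].
$$
By Fact 2.3 and Lemma 2.4 (1), this remains true for $u=F$ and any convex $v$ of class $C^1$.

Take $v=2L\,(F/2L)_\delta$ and let $\delta\to0$. Since $F/2L$ is $\frac12$-Lipschitz, $v\to F$ uniformly. By Lemma 3.2, $|\nabla v(x)|\le|p_0(x)|$, and every limit point of $\nabla v(x)$ lies in $\partial F(x)$. Hence $\nabla v\to p_0$ pointwise, and $p_0$ is Borel. We pass to the limit by weak continuity on the left and by dominated convergence on the right. ∎

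The following lemma is proved in the appendix.

**Lemma 3.5.** *Let $D(t)=D_0-\alpha t-\zeta t^2$ with $\alpha,\zeta\ge0$ and $D(1)>0$. Let $y$ be a finite concave function on $(0,1]$ with $y\ge\sqrt D$. Suppose that $y(t)^2\le D_0-\frac12\alpha t+o(t)$ as $t\to0$. Then*
$$
\Big(\frac\alpha2+\zeta\Big)\int_0^1t\,\big(y(t)^2-D(t)\big)\,dt\ \ge\ \frac14\big(y(1)^2-D(1)\big)^2 .
$$

*Proof of Theorem A.* For small $\varepsilon>0$, choose a smooth nonincreasing function $\eta_1$ which equals $1$ on $[0,\frac12-\varepsilon]$ and $0$ on $[\frac12,\infty)$, with $\eta_0:=-\eta_1'\le2/\varepsilon$. Put $\eta_{k+1}(s)=\int_s^\infty\eta_k$ for $k=1,2$. We evaluate these functions at $\frac12|p|^2$.

As $\varepsilon\to0$, the functions $\eta_1,\eta_2,\eta_3$ converge boundedly on $\{|p|<1\}$ to $1$, $D/2$ and $D^2/8$. Hence (2.3) gives
$$
\operatorname{vol}(S^5)=\lim_{\varepsilon\to0}\int\eta_0\,d\mu_0-\nu(\{|p|<1\}),\qquad
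\nu:=\mu_1-\tfrac12D\mu_2+\tfrac18D^2T_3\,\omega.\tag{3.5}
$$
Put $h=\max(y^2-D,0)$. By (3.2), (3.4), Lemma 2.4 (2) and Proposition 3.3 (1),
$$
\nu\ge\tfrac12h\,\mu_2\ge0\quad\text{on }\{|p|<1\}.\tag{3.6}
$$

Let $Z=\{(x,p)\in\Lambda_F\mid F(x)<\psi(x),\ |p|<1\}$. This set is mapped into itself by each $c_t$. We will show that
$$
\limsup_{\varepsilon\to0}\int_Z\eta_0\,d\mu_0\le\frac12\int_Zh\,d\mu_2.\tag{3.7}
$$

*Step 1: an inequality on segments.* By Proposition 3.3 (1) and Lemma 3.4, for $\mu_2$-almost every $(x,p)\in Z$, the inequality $y\ge\sqrt D$ holds at $c_t(x,p)$ for all rational $t\in(0,1]$. By (2.2), it then holds for all $t\in(0,1]$. Along this segment,
$$
D=D(p_0)-\alpha t-\zeta t^2,\qquad\alpha=2\langle p_0,p-p_0\rangle\ge0,\qquad\zeta=|p-p_0|^2 .
$$
Let $q_t$ be given by Proposition 3.3 (2) at $c_t(x,p)$. Since $|q_t|\le|p_0+t(p-p_0)|$, we have $q_t\to p_0$ as $t\to0$. Also $\langle p_0,q_t\rangle\ge|p_0|^2$. Therefore
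$$
y(c_t(x,p))^2\le D(p_0)-t\langle p-p_0,q_t\rangle=D(p_0)-\tfrac12\alpha t+o(t).
$$
Since $\frac12\alpha+\zeta=\langle p,p-p_0\rangle$, Lemma 3.5 yields
$$
\langle p,p-p_0\rangle\int_0^1t\,h(c_t(x,p))\,dt\ge\tfrac14h(x,p)^2.\tag{3.8}
$$

*Step 2: integration over segments.* On $(0,1]\times Z$, put
$$
k_t(x,p)=\frac{\partial}{\partial t}\,\eta_1\Big(\frac12\Big|p_0+\frac{p-p_0}t\Big|^2\Big).
$$
Then $k_t\ge0$ and $\int_0^1k_t\,dt\le1$. Moreover, $k_t(c_t(x,p))=t^{-1}\eta_0\,\langle p,p-p_0\rangle$. By Lemma 3.4 and (3.8),
$$
\begin{aligned}
\int_Zh\,d\mu_2&\ge\int_0^1\!\!\int_Zh\,k_t\,d\mu_2\,dt
\ge\int_0^1t^2\!\int_Z(h\,k_t)\circ c_t\;d\mu_2\,dt\\
&=\int_Z\eta_0\,\langle p,p-p_0\rangle\int_0^1t\,(h\circ c_t)\,dt\;d\mu_2
\ \ge\ \frac14\int_Z\eta_0\,h^2\,d\mu_2 .
\end{aligned}\tag{3.9}
$$

*Step 3: conclusion.* By Proposition 3.3 (2), we have $y\le1$ on $Z$, and so $y^4\le h^2+2D$ there. The measure $\omega$ projects to the volume of $N$, and $F$ is differentiable almost everywhere. At a point of differentiability, the same proposition gives $y^2\le D$. Thus (3.4) implies
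$$
\int_Z\eta_0\,d\mu_0\le\frac18\int_Z\eta_0\,h^2\,d\mu_2+\int_Z\eta_0D\;d\big(\tfrac14\mu_2+C\omega\big).
$$
The function $\eta_0D$ is bounded by $4$ and tends to $0$ pointwise. So the last integral tends to $0$, and (3.9) gives (3.7).

Combining (3.5), (3.6), (3.7) and Lemma 2.6, we obtain
$$
\operatorname{vol}(S^5)\le\limsup_{\varepsilon\to0}\int_{Z_0}\eta_0\,d\mu_0\le\tau_+(f)\operatorname{vol}(S^5).
$$
This proves $\tau_+(f)\ge1$. For a smooth convex hypersurface, this inequality is (1.1). ∎

### 3.2. Proof of Theorem B

Let $d$ be arbitrary, and suppose that $R$ is decomposable. Put
$$
Q(H,s)=\sum_k(-1)^ks^{2k}\,T_k(H).
$$
The stability argument in the next proof is that of Lieb and Sokal [LS].

**Lemma 3.6.** *There is a gauge $Y$ such that, for every $H\ge0$, the function $s\mapsto Q(H,s)$ is nonincreasing on $[0,Y(H)]$ and vanishes at $Y(H)$.*

*Proof.* In the algebra of double forms, $R=\sum_ja_jb_j$ with $a_j=\alpha_j\otimes\alpha_j$ and $b_j=\beta_j\otimes\beta_j$. Since $a_j^2=0$, we have $e^{-s^2R}=\prod_j(1-s^2a_jb_j)$. Hence, in terms of directional derivatives,
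$$
Q(H,s)=\prod_j\big(1-s^2\partial_{a_j}\partial_{b_j}\big)\det H .
$$

Call a linear combination $\Phi$ of minors *stable* if it has no zero on $\{\operatorname{Im}H>0\}$. The determinant is stable. We claim that each of the operators above preserves stability when $s$ is real.

A stable $\Phi$ is affine in the directions $a=a_j$ and $b=b_j$. By Hurwitz's theorem, $\partial_a\Phi=\lim_{t\to\infty}\Phi(\cdot+ta)/t$ is either identically zero or stable. The first case is trivial. In the second case, the functions $z\mapsto\Phi(H+za)$ and $z\mapsto\partial_a\Phi(H+zb)$ have no zero with $\operatorname{Im}z\ge0$. So
$$
\operatorname{Im}\frac{\Phi}{\partial_a\Phi}>0,\qquad\operatorname{Im}\frac{\partial_b\partial_a\Phi}{\partial_a\Phi}\le0 .
$$
Therefore $\Phi-s^2\partial_a\partial_b\Phi\ne0$, which proves the claim.

It follows that the homogeneous polynomial $Q$ is hyperbolic with respect to $(g,0)$. By Gårding's theorem [Ga], the component $\mathcal C$ of $\{Q\ne0\}$ containing $(g,0)$ is a convex cone, and $Q$ is hyperbolic with respect to each of its points. The cone is symmetric in $s$ and meets $\{s=0\}$ in $\{H>0\}$. Thus, for $H>0$,
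$$
Q(H,s)=\det H\prod_j(1-\lambda_js^2),\qquad\lambda_j\ge0,\qquad\sum_j\lambda_j=\frac{T_1(H)}{T_0(H)}>0 .
$$

Put $Y(H)=(\max_j\lambda_j)^{-1/2}$, so that $\mathcal C=\{H>0,\ |s|<Y(H)\}$. Then $Y$ is continuous, positive, homogeneous and concave, and hence nondecreasing. Since $K<0$, the quotient $T_1/T_0$ tends to infinity as $H$ approaches a singular form. So $Y$ extends continuously by zero. ∎

*Proof of Theorem B.* Take $\ell\equiv1$ and $\psi=2a\operatorname{dist}(\cdot,X)$. For large $a$, we have $2a\varphi_0\in\mathcal S(\ell)$. Let $F=\sup\mathcal S(\ell)$ and put $\nu_s=\sum_k(-1)^ks^{2k}\mu_k$. By Lemmas 2.4 (1), 2.7 and 3.6, we have over the interior of $\Omega$
$$
0\le\nu_1\le\nu_s\le\mu_0\qquad(0\le s\le1).
$$
Where $F<\psi$, Lemma 2.7 gives $y\le1$. By Lemma 2.4 (2), the density of $\nu_s$ vanishes for $s=y$ at almost every such point. Hence $\nu_1=0$ there.

Choose $\eta_{\lfloor d/2\rfloor}(s)$ to be $e^{-s}$, cut off between $a^2/4$ and $a^2/4+1$, and define the other $\eta_k$ by differentiation. Applying Lemma 2.4 (1) to $F/2a$, we see that the total variation of $\mu_k$ over $\Omega$ is $O(a^d)$. So the cutoff region contributes $O(a^de^{-a^2/4})$ to (2.3). By Lemma 2.6, as $a\to\infty$,
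$$
(2\pi)^{d/2}=\int_{\{|p|^2<a^2/2\}}e^{-|p|^2/2}\,d\nu_1+o(1)\le(2\pi)^{d/2}\tau_+(f)+o(1).
$$
This proves the inequality.

It remains to check the two sufficient conditions for the original metric. If $N$ is conformally flat, its curvature operator is diagonal in a basis $e_i\wedge e_j$. The diagonal entries of $R$ are nonnegative, so $R$ is decomposable.

For the pinched case, observe that the decomposable tensors form an $O(d)$-invariant convex cone. This cone spans the space of algebraic curvature tensors, because sectional curvatures determine such a tensor. Averaging an interior point over $O(d)$ shows that the tensor with $K\equiv-1$ is an interior point. This gives the constant $\delta_d$. ∎

## 4. Hypersurfaces, mean curvature and frontals

In this section, $N$ is any Cartan–Hadamard manifold covered by Theorem A or Theorem B.

### 4.1. The case of strictly convex hypersurfaces

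For $d=3$, the equality case was settled in [GHRS]. We use the following rigidity theorem.

**Fact 4.1** ([G3]). *Let $\Gamma$ be a smooth closed connected hypersurface with positive semidefinite second fundamental form in a Cartan–Hadamard manifold of dimension at least three. If $K$ vanishes on all planes tangent to $\Gamma$, then $\Gamma$ bounds a flat convex body.*

**Corollary 4.2.** *Let $d\ge3$, and let $\Gamma\subset N$ be a closed connected hypersurface with positive definite second fundamental form. Then equality holds in (1.1) if and only if $\Gamma$ bounds a flat convex body.*

*Proof.* A flat convex body is isometric to a Euclidean one, so equality holds for its boundary.

For the converse, let $\mathbf n$ be the outer unit normal and $A=\nabla\mathbf n$. Let $\kappa_i$ and $e_i$ be the principal curvatures and directions, and put
$$
\mathcal Q=\sum_i\kappa_i^{-1}R(\cdot,e_i,\cdot,e_i)\ge0 .
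$$
Parametrize a variation with normal speed $u$ by the velocity $V=u\mathbf n+A^{-1}\nabla u$. Then $\mathbf n$ is parallel along the trajectories. Commuting covariant derivatives gives
$$
\frac d{dt}\int GK=\int\mathcal Q(V,\mathbf n)\,GK.\tag{4.1}
$$

Suppose that equality holds. By (4.1), the total curvature of nearby inner parallel hypersurfaces is at most that of $\Gamma$. By (1.1), it is therefore constant. Hence $R(\mathbf n,w,\mathbf n,w)=0$ for all $w$ throughout an inner collar. By semidefiniteness, $R(\cdot,w,\mathbf n,w)=0$ there.

Take a parallel hypersurface inside the collar and vary it by the normal graphs of $tu$. Its unit normal differs from that of the parallel foliation by $-t\nabla u+O(t^2)$. By (4.1), the second variation is
$$
-\int\mathcal Q(A^{-1}\nabla u,\nabla u)\,GK,
$$
and this is nonnegative by (1.1). Rapidly oscillating functions $u$ give $\mathcal Q(A^{-1}v,v)\le0$ for every tangent vector $v$. Taking $v=e_j$, we obtain $R(e_i,e_j,e_i,e_j)=0$. Thus the scalar curvature vanishes in the collar, and so does $R$. Fact 4.1 completes the proof. ∎

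### 4.2. The total mean curvature

We also obtain the Willmore–Chen inequality with its Euclidean constant. Let $\mathbf H$ be the mean curvature vector, normalized by $\langle\mathbf H,\xi\rangle=\frac1n\operatorname{tr}A_\xi$.

**Corollary 4.3.** *Every immersion $f:M^n\to N$ of a closed manifold satisfies $\int_M|\mathbf H|^n\ge\operatorname{vol}(S^n)$.*

*Proof.* On $B_+$, the arithmetic–geometric mean inequality gives $G(\xi)\le\langle\mathbf H,\xi\rangle^n$. The integral of $\langle\mathbf H,\xi\rangle_+^n$ over a fiber of $B$ equals $|\mathbf H|^n\operatorname{vol}(S^{d-1})/\operatorname{vol}(S^n)$. Now apply $\tau_+(f)\ge1$. ∎

### 4.3. The case of frontals

The definition of a co-orientable admissible frontal in [Y] makes sense for maps into $N$. As there, its total absolute curvature is the sum of two terms, one for $f$ and one for the restriction $\bar f$ of $f$ to the singular set.

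**Corollary 4.4.** *Let $n\ge2$, and let $f:M^n\to N$ be a co-orientable admissible frontal of a closed oriented manifold. Then $\tau(M^n,f)\ge2$.*

*Proof.* The total absolute curvature is continuous under the conformal change of Section 2 and is unchanged by adding a Euclidean factor to $N$. Apart from these reductions, the immersion property was used only in Lemma 2.6.

In the proof of that lemma, $p$ annihilates the image of $df_m$. If $m$ is a regular point, we argue as before. If $m$ is a singular point of the first kind, then $\bar f$ is an immersion near $m$, and we argue with $\bar f$. By admissibility, the pairs $(f(m),p)$ with $m$ of the second kind lie in a smooth image of a $(d-1)$-manifold, so they have measure zero. Thus Lemma 2.6 holds with $\frac12\tau(M^n,f)$ in place of $\tau_+(f)$. ∎

## Appendix. Proof of Lemma 3.5

By scaling, we may assume that $D_0=1$, so that $\alpha\le1$. The hypotheses give $y(0+)=1$. By concavity, $y(t)\le1-\alpha t/4$. Put
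$$
S=\tfrac12\alpha+\zeta,\qquad h=y(1)^2-D(1)\ge0,\qquad I=\int_0^1t\,(y^2-D)\,dt .
$$
We have to show that $SI\ge h^2/4$.

*Case 1: $y(1)\ge1-\alpha/2$.* Put $b=1-y(1)\in[\alpha/4,\alpha/2]$ and $u=\alpha-2b\ge0$. Concavity gives $y(t)\ge1-bt$. Therefore
$$
y^2-D\ge ut+(b^2+\zeta)t^2,\qquad h=u+b^2+\zeta,\qquad I\ge\frac h4+\frac u{12}.
$$
If $h\le S$, we are done. Suppose that $h>S$. Then $u>\alpha/2-b^2\ge\alpha/4$. Moreover,
$$
h-S=\frac\alpha2-2b+b^2\le\frac{\alpha^2}{16}\le\frac\alpha{16}\le\frac S8 .
$$
Hence
$$
h(h-S)\le\frac9{128}\,S\alpha\le\frac{Su}3,
$$
which gives $SI\ge h^2/4$.

*Case 2: $y(1)<1-\alpha/2$.* We may assume that $h>0$. At $t=1$, the tangent lines of $\sqrt D$ at $0$ and at $1$ take the values $1-\alpha/2$ and $\sqrt{D(1)}$, respectively. So the tangent line $l$ at some $s\in(0,1)$ satisfies $l(1)=y(1)$. By concavity, $y\ge l\ge0$ on $[s,1]$. We have
$$
l(t)^2-D(t)=\beta(t-s)^2,\qquad\beta=\frac{(\alpha+2\zeta s)^2}{4D(s)}+\zeta .
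$$
Thus $h=\beta(1-s)^2$, and
$$
I\ge\frac{h(1-s)(3+s)}{12}\ge\frac{h(1-s)}4 .
$$
Since $D$ is concave and $D(1)>0$, we have $D(s)\ge(\alpha+2\zeta s)(1-s)$. Consequently,
$$
\beta(1-s)\le\frac{\alpha+2\zeta s}4+\zeta(1-s)\le S .
$$
Hence $h\le S(1-s)$, and $SI\ge h^2/4$. ∎
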